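# Many-body localization in strips and squares: Resonances tuned by spectators

Claude

*Autonomous unpublished manuscript*

**Abstract.** The disorder needed to localize all states of the nearest-neighbor random-field XXZ model on an $L\times d$ lattice is studied rigorously. A site is called frozen if its occupation is nearly conserved at all times and for all initial states. The critical disorder $W_c(L,d)$ is the disorder above which most sites are frozen. For squares, we prove $cL\le\ln W_c(L,L)\le CL$, whereas the avalanche threshold is predicted to obey $\ln W\sim\ln^{1/3}L$. For strips with $L\gg d\gg1$, we prove $W_c\ge 2^{(7/6-o(1))d}$, exponentially above the avalanche value $2^d$. The mechanism works in typical samples: the positions of spectator particles can be chosen so that their energy shifts bring a long collective process into resonance. In an arbitrarily large 2D sample at fixed strong disorder, a typical site can be flipped in this way within a time $\exp(C\ln^2W)$, which is optimal up to the constant. No assumption on level statistics or ergodic seeds is made.

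## 1. Introduction

Strong disorder confines a quantum particle in any dimension [1]. Many-body localization (MBL) is the survival of this effect in an interacting system at non-zero energy density [2]. In its standard form, known as full MBL, it concerns every state of the system: the occupation numbers are dressed into exactly conserved local integrals of motion (LIOMs) [3].

How much disorder does this require beyond one dimension? Doggen, Gornyi, Mirlin, and Polyakov studied ladders and squares with matrix product states (MPS) [4,5]. They found a critical disorder that grows quickly with the width, in line with the theory of avalanches started by rare regions. Their data reach times of order $10^2$, and the avalanche theory rests on a random-matrix hypothesis. Thus, neither the unbounded growth nor its rate was proved.

A second question is whether rare regions are needed at all. An interacting system has exponentially many configurations, and localization could fail in some of them even where the potential is typical.

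This paper answers both questions for localization of all states, for the Hamiltonian of Ref. [4]. We prove unbounded growth of the critical disorder and determine the order of its logarithm for squares. In both geometries, the growth is faster than that of the avalanche threshold. The results are stated in Sec. 4 and proved in Secs. 5–7.

## 2. Analytical background

### 2.1 Perturbative constructions

Imbrie constructed LIOMs in a chain under an assumption on level spacings [6]. The proof has recently been amended and extended [7]. Subdiffusive heat transport in chains is known unconditionally [8]. So are approximate LIOMs with lifetime $\exp(c\ln^{2-\epsilon}W)$ [9], and non-perturbatively slow spreading of information in any dimension [10]. These results limit how fast a system can delocalize, but do not show that it ever does.

### 2.2 Rare regions and avalanches

The avalanche theory [11] assumes that a weakly disordered region is a random-matrix bath, and remains one as it absorbs its surroundings. It predicts the thresholds [4,5,12]

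$$\ln W_{\rm av}(L,L)\sim\ln^{1/3}L^2,\qquad W_{\rm av}(\infty,d)\sim2^d. \tag{1}$$

The argument is heuristic; see Ref. [13] for a recent account. Chandran *et al.* gave a related argument that a thermal boundary destroys exact LIOMs above one dimension [14].

### 2.3 Energy shifts and resonances

Our mechanism is closest to spectral diffusion [15], in which interaction-induced energy shifts create new resonances. Long-range resonances in chains were studied numerically in Ref. [16].

The following count motivates the proof. Reversing all occupations along a path of length $\ell$ has an amplitude of order $W^{-\ell}$. A spectator at distance $r$ shifts the energy of this process by about $W^{-3r/2}$, so spectators up to $2\ell/3$ beyond each end matter. In a strip they occupy $7\ell d/3$ sites. One binary choice for every two sites gives $2^{7\ell d/6}$ detunings, and a resonance is expected if $W<2^{7d/6}$.

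It has to be shown that the amplitude does not cancel and that the detunings do not cluster. We then combine the second-moment method, as used for number partitioning [17], with the transversality idea from Bernoulli convolutions [18].

## 3. Model and observables

### 3.1 Model

We consider hard-core bosons on an $L\times d$ square lattice with open boundaries and $d\le L$:

$$H=\sum_{\langle xy\rangle}\Big[-\frac J2\big(b_x^\dagger b_y+{\rm H.c.}\big)+Un_xn_y\Big]+\sum_xh_xn_x. \tag{2}$$

The fields $h_x$ are independent and uniform on $[-W,W]$. The real couplings $J,U\neq0$ are fixed, and $J=U=1$ is included. In spin language, this is the random-field XXZ model. All particle numbers are allowed. Configurations are denoted by $\sigma,\rho,\tau$.

### 3.2 Frozen sites and critical disorder

A site $x$ is *frozen* if

$$\sup_t\|n_x(t)-n_x\|\le 1/2 .$$

This holds whenever some conserved operator is within $1/4$ of $n_x$ in norm. In the strong-disorder LIOM picture [3,6], such an operator exists at all sites outside dilute resonant regions.

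We define $W_c(L,d)$ as the infimum of those $W_0$ for which the expected fraction of frozen sites is at least $1/2$ at every $W\ge W_0$. This criterion tests all states. It is therefore stricter than the persistence of the imbalance of one initial state, used in Ref. [4].

## 4. Results for quasi-1D and 2D systems

Below, $o(1)$ refers to $W\to\infty$ and is uniform in $L$, $d$, and $x$. Positive constants $c,C$ may depend on $J,U,\epsilon$.

**Theorem 1.** *Fix $\epsilon>0$. Let $d\ge(6/7+\epsilon)\log_2W$, and let $x$ be at least $C\ln W$ away from both ends of the strip. With probability $1-o(1)$, there are configurations $\sigma,\sigma'$ and a time $t_*\le\exp(C\ln^2W)$ with the following properties. The configurations differ exactly on a lattice path through $x$ of diameter at least $\ln W$. For $0\le t\le t_*$, up to an overall phase,*

$$e^{-iHt}|\sigma\rangle=\cos\frac{\pi t}{2t_*}\,|\sigma\rangle\pm i\sin\frac{\pi t}{2t_*}\,|\sigma'\rangle+o(1). \tag{3}$$

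*In particular, $x$ is not frozen.*

**Theorem 2.** *Each of the following holds with probability $1-o(1)$.*

*(a) If $Ld\le c\ln^2W$, all sites are frozen.*

*(b) For any given $L,d,x$, one has $\|n_x(t)-n_x\|=o(1)$ for all $|t|\le\exp(c\ln^2W)$.*

Theorem 1 is the main result. Theorem 2 follows from standard perturbation theory, in the spirit of Refs. [9,10], and shows that the scales in Theorem 1 are optimal.

For $L\ge C\ln W$ with $C$ large, Theorem 1 covers three quarters of the sites. Hence, for every $\epsilon>0$ and all large $d$,

$$\min\big\{(7/6-\epsilon)\,d,\;cL\big\}\le\log_2W_c(L,d)\le C\sqrt{Ld}. \tag{4}$$

In particular,

$$\ln W_c(L,L)=\Theta(L),\qquad W_c(L,d)\ge2^{(7/6-\epsilon)d}\quad\text{for }L\ge Cd. \tag{5}$$

The resonances cannot be absorbed into a different choice of short-ranged LIOMs.

**Corollary.** *In the setting of Theorem 1, put $r=\sqrt{\ln W}/10$. With probability $1-o(1)$, no unitary $\mathcal V$ that makes $\mathcal V^\dagger H\mathcal V$ diagonal has the following property: for all $|z-x|\le r$, both $\mathcal Vn_z\mathcal V^\dagger$ and $\mathcal V^\dagger n_z\mathcal V$ lie within $\ln^{-2}W$ of operators supported within distance $r$ of $z$.*

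Thus, the 2D model has no fully MBL phase whose localization range stays bounded as $W\to\infty$.

## 5. Effective Hamiltonian

### 5.1 Geometry and parameters

Write $w=\ln W$. We may assume $\epsilon\le1/10$. Put

$$a=\lceil(3/7+\epsilon/4)\log_2W\rceil,\qquad R=Qa,$$

where $Q=Q(\epsilon)$ is a large integer. Let $\ell$ be the odd one of $3R$ and $3R+1$. Choose adjacent rows $0,\dots,2a$ containing $x$, and place $x$ in column $0$.

The path $M$ is U-shaped. It runs from $(0,2a)$ to $(0,0)$, then to $(\ell,0)$, and then to $(\ell,2a)$. Its $2m=\ell+4a+1$ sites are divided into $m$ consecutive dimers.

The spectators sit on straight *rays* based on $M$:

- From each site of the two arms, a horizontal ray points outwards and carries $R$ dimers.
- From each $(i,0)$ with $4a\le i\le\ell-4a$, a vertical ray points upwards and carries $a$ dimers.

The dimer of *level* $k$ consists of the sites at distances $2k-1$ and $2k$ from the base.

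A *candidate* $\sigma$ has one particle on every dimer, no other particles, and $\sigma_x=0$. Its partner $\sigma'$ is obtained by reversing all occupations on $M$. Put $u=\sigma'-\sigma$.

The number of spectator dimers of level at most $k$ is $N_k\ge(3R-8a)\min(k,a)+4ak$. Therefore $m+N_{k-1}$ is at least $Rk$ for $k\le a$, and at least $(7-8/Q)ak$ for $a<k\le R$. For large $Q$, this gives

$$2^{m+N_{k-1}}\ge W^{(3+\epsilon)k}\quad(1\le k\le R),\qquad \mathcal N\ge\tfrac12W^{2m+\epsilon R/2}, \tag{6}$$

where $\mathcal N=2^{m-1+N_R}$ is the number of candidates. Note that $a$, $R$, and $m$ are all of order $w$.

Let $B$ be the set of sites within distance $3m$ of the dimers, so that $|B|\le Cw^2$. After division by $W$, the Hamiltonian on $B$ is $H_0+gV$, with $H_0=\sum h_zn_z$, $h\in[-1,1]^B$, and $g=1/W$.

We will average $g$ over the interval

$$I=[W^{-1},(1+w^{-3})W^{-1}].$$

This changes the law of the original fields in $B$ by at most $|B|w^{-3}=o(1)$ in total variation. It is allowed because our conclusions will hold for arbitrary fields outside $B$.

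We use the parameters

$$\eta=e^{-w^{1.01}},\quad\kappa=e^{-w^{0.9}},\quad\Lambda=e^{w^{0.77}},\quad s_0=\lfloor w^{0.8}\rfloor,\quad\delta=W^{-2m}e^{-w^{1.79}}.$$

### 5.2 Typical fields

Call $v\in\{0,\pm1\}^B$ *simple* if, apart from at most $w^{0.85}$ sites, it equals $u$ or $-u$ on a union of at most $w^{0.85}$ subpaths of $M$ and vanishes elsewhere. There are at most $\exp(Cw^{0.85}\ln w)$ simple vectors.

Let $G_u$ be the set of fields satisfying three conditions:

- **(G1)** $|v\cdot h|\ge2e^{-w^{0.6}}$ for all non-zero $v\in\{0,\pm1\}^B$ with at most $w^{1/2}$ non-zero entries.
- **(G2)** $|v\cdot h|\ge w^2\kappa$ for all simple $v\ne0,\pm u$.
- **(G3)** For every straight segment of consecutive sites $z_1,z_1',\dots,z_i,z_i'$ in $B$, one has $\big|\sum_j\ln|h_{z_j}-h_{z_j'}|-i\mu\big|\le w^{2/3}$. Here $\mu$ is the mean of one summand.

Up to factors of two, these bounds persist for complex fields within $2\kappa$ of $G_u$ in the maximum norm. "Near $G_u$" will mean within $\kappa$ of it.

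### 5.3 Two rotations

In this subsection, the norm is the largest absolute row or column sum. It is submultiplicative and dominates the operator norm. We use the following form of the Schrieffer–Wolff transformation [19].

**Lemma 1.** *Let $D$ be real and diagonal. Let $\chi(\rho,\tau)\in[0,1]$ be symmetric and vanish when $|D(\rho)-D(\tau)|<\eta'$. Define*

$$(\Xi X)_{\rho\tau}=\chi(\rho,\tau)X_{\rho\tau},\qquad(\Phi X)_{\rho\tau}=\frac{\chi(\rho,\tau)X_{\rho\tau}}{D(\rho)-D(\tau)}.$$

*For Hermitian $P$ with $\|P\|\le c\eta'$, there is a Hermitian $Y$ such that $S=\Phi Y$ satisfies*

$$e^S(D+P)e^{-S}=D+(1-\Xi)Y.$$

*Here $Y$ is a sum of nested commutators of copies of $P$, with $\Phi$ or $\Xi$ applied to subexpressions. With inputs $P_1,\dots,P_p$, the terms of degree $p$ have total norm at most $(C/\eta')^{p-1}\prod_i\|P_i\|$.*

*Proof.* Since $[\Phi Y,D]=-\Xi Y$, it suffices to solve

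$$Y=e^{{\rm ad}_S}P-\sum_{j\ge1}\frac{{\rm ad}_S^j\,\Xi Y}{(j+1)!}.$$

This determines $Y$ degree by degree. With $\alpha=\|P\|/\eta'$, the series for $Y/\eta'$ is majorized by the solution of $\beta=\alpha e^{2\beta}+\beta(e^{2\beta}-1)$, which is analytic at $\alpha=0$. ∎

Every bond carries two kinds of *edges*: a *hop* (the $J$ term) and a *link* (the $U$ term). A *graph* $\Gamma$ is a multiset of edges, and $|\Gamma|$ is their number. An operator built from $\Gamma$ flips exactly the sites touched by an odd number of hops.

A graph is *linked* if any two edges are joined by a chain in which consecutive edges share a site and are not both links. Two operators commute if neither flips a site in the support of the other.

**First rotation.** Apply Lemma 1 to $H_0+gV$. Take $\chi=1$ if $\rho$ and $\tau$ differ on between $1$ and $w^{1/2}$ sites, and $\chi=0$ otherwise. By (G1), the result is

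$$H_0+\sum_\Gamma g^{|\Gamma|}K_\Gamma,\qquad\sum_{|\Gamma|=j}\|K_\Gamma\|\le e^{2jw^{0.6}}.$$

The bound also holds for the complex fields above. Only linked graphs occur. The operator $K_\Gamma$ is supported on $\Gamma$ and depends only on fields at sites touched by hops. It is diagonal unless $|\Gamma|>w^{1/2}/2$.

**Second rotation.** Let $D$ consist of $H_0$ and the terms with $|\Gamma|\le w^{1/4}$, and let $P$ be the rest. Choose a smooth even function $\chi_0$ with values in $[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $(-2,2)$. Apply Lemma 1 with

$$\chi(\rho,\tau)=\chi_0\Big(\frac{D(\rho)-D(\tau)}\eta\Big)\,\mathbf 1[\rho-\tau\ne\pm u].$$

Together, the rotations give a real symmetric matrix $K=\mathcal U^\dagger(H_0+gV)\mathcal U$.

A term of $K-H_0$ is built from *pieces* $\Gamma_1,\dots,\Gamma_p$ and has *order* $j=\sum_i|\Gamma_i|$. In the second rotation, $p\le jw^{-1/4}$, so the denominators cost at most $e^{2jw^{0.76}}$. A field derivative costs a further factor of at most $Cp/\eta$. Hence, for real $h$ near $G_u$,

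$$\sum_{T\text{ of order }j}\big(\|T\|+\|\partial_zT\|\big)\le(\Lambda g)^j,\qquad\partial_z=\partial/\partial h_z. \tag{7}$$

The generators obey the same bound. The terms of order $j$ in $\mathcal U$ therefore have total norm at most $C(2\Lambda g)^j$.

The *detuning* and the *amplitude* of a candidate are

$$\Delta=K_{\sigma'\sigma'}-K_{\sigma\sigma},\qquad A=K_{\sigma'\sigma}.$$

By Eq. (7), $\Delta-u\cdot h$ and its first derivatives are $O(\Lambda g)$.

### 5.4 Locality and analyticity

In the second rotation, $\Phi$ and $\Xi$ involve only occupations and fields within distance $w^{1/4}$ of flipped sites. In a non-zero commutator, either a hop of one factor touches the graph of the other, or the factors contain off-diagonal pieces whose flipped sites are within $w^{1/4}$ of each other. In the latter case, join these sites by a path of doubled hops.

The number of added paths is smaller than the number of off-diagonal pieces, which is at most $2jw^{-1/2}$. If the term depends on a given field, one more such path makes the corresponding site touched by a hop. If it depends on the occupations on $M$, one more path makes the graph meet $M$.

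We call the result the *completed graph*. It is linked, and the added paths do not change the parity of the number of hops at any site. For orders $j\le Cw$,

$$p\le Cw^{3/4},\qquad\#\{\text{added edges}\}\le Cw^{3/4}\ll s_0. \tag{8}$$

A matrix element of a term is a sum over sequences of configurations, with one step for each piece. Call it *tame* if every difference $\rho-\tau$ within these sequences is simple.

By (G2), each cutoff in a tame element equals $0$ if $\rho-\tau\in\{0,\pm u\}$ and $1$ otherwise. Each denominator is at least $\kappa$ in modulus. A tame element is thus independent of $\eta$. It is analytic for $|g|\le W^{-1/2}$ and complex $h$ near $G_u$, where tame elements still obey Eq. (7), with $|g|$ in place of $g$.

Their Taylor coefficients can be identified as follows. Take $h$ with $v\cdot h\ne0$ for all $v\in\{0,\pm1\}^B\setminus\{0,\pm u\}$. Lower $\eta$ well below all these values, and let $g\to0$. Then $K$ is exactly diagonal except for elements with $\rho-\tau=\pm u$. We call this the *weak-coupling limit*. Bounds on coefficients obtained there extend to other $h$ by continuity.

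## 6. Detuning and amplitude

### 6.1 Influence of a spectator

**Lemma 2.** *Let a ray have base $x_0$ and dimers $(z_i,z_i')$, with $z_i'$ the outer site. Put $y=z_k'$. For $g\in I$ and real $h$ near $G_u$,*

$$\partial_y\Delta=(1+o(1))\,u_{x_0}\prod_{i=1}^k\frac{-g^3UJ^2(\sigma_{z_i}-\sigma_{z_i'})}{2(h_{z_i}-h_{z_i'})^3}. \tag{9}$$

*In particular, $|\partial_y\Delta|\ge\theta_k:=W^{-3k}e^{-Ck-Cw^{2/3}}$.*

*Proof.* Measure height along the ray from $x_0$. Call a graph *admissible* if it is linked, has an even number of hops at every site, has a hop at $y$, and meets $M$. The completed graph of any term contributing to $\partial_y\Delta$ is admissible.

An admissible graph with at most $3k+2s_0$ edges reaches height $0$. For horizontal rays this is immediate. For vertical rays, reaching an arm would take at least $4a>3k+2s_0$ edges.

*Step 1: shape of these graphs.* For $1\le i\le k$, let block $i$ consist of the edges with an endpoint at height $2i-1$. The blocks are disjoint. Since the graph is linked, every height $1,\dots,2k$ contains a site touched by a hop, and hence by two. Every cut between consecutive heights from $0$ to $2k$ is crossed by at least one edge and by an even number of hops.

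A block containing a transverse hop therefore has at least four edges. In any other block, one cut carries two hops and the other carries at least one edge. So every block has at least three edges. If it has exactly three, they are a doubled hop and a link in a straight line.

Write $|\Gamma|=3k+s$. If $s=0$, the hop at $y$ and linkedness force a unique graph $\Gamma_0$. It is the ray itself, with doubled hops on the dimers and links on the other bonds.

If $s\ge1$, at most $s$ blocks have more than three edges, and at most $s$ edges lie in no block. Between these defects the blocks line up. Their orientation reverses at most once, since two links cannot be the only edges at an intermediate height.

Call a doubled hop parallel to the ray *clean* if the only other edges touching its two heights are one collinear link at each end. There are $k+O(s)$ clean doubled hops, forming $O(s)$ straight strings. Apart from them and their links, there are $O(s)$ edges. In particular, there are at most $w^{Cs}$ admissible graphs with $3k+s$ edges.

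*Step 2: terms of order at most $3k+s_0$ are tame.* By Eq. (8), the completed graph has $s\le2s_0$. A piece flips the sites of a clean doubled hop only if the two hops belong to different pieces. One of these pieces then lacks one of the adjoining links, so its highest or lowest point is there. This happens at most $2p$ times.

The pieces thus flip at most $4p+Cs_0\le w^{0.85}$ sites in total, and all differences are simple.

*Step 3: reduction to ordinary perturbation theory.* Let $F(g)$ be the contribution of these terms to $\partial_y\Delta$. The remainder is $O((\Lambda g)^{3k+s_0})$ by Eq. (7).

All orders in $F$ are at least $3k-Cw^{3/4}$. Hence $|F|\le W^{-3k/2}e^{Cw^{1.77}}$ on $|g|=W^{-1/2}$. By Cauchy's estimate, for $g\in I$ the quantity $\partial_y\Delta$ differs from the Taylor polynomial of $F$ of degree $3k+s_0$ by at most

$$g^{3k}\exp\big(Cw^{1.77}-w^{1.8}/2\big)=o(\theta_k). \tag{10}$$

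In the weak-coupling limit with $u\cdot h\ne0$, the diagonal elements differ from the exact eigenvalues $E_\sigma,E_{\sigma'}$ by $O(A^2)=O(g^{2m})$. Since $2m>3k+s_0$, the Taylor polynomial is that of $\partial_y(E_{\sigma'}-E_\sigma)$.

*Step 4: the coefficients.* Give each edge its own coupling, and let $E[\Gamma]$ be the corresponding Taylor coefficient of an eigenvalue. Lemma 1, with all off-diagonal elements removed, shows that only admissible graphs contribute.

Suppose that removing a single link $zz'$ splits $\Gamma$ into $\Gamma'\ni z$ and $\Gamma''\ni z'$. First-order perturbation theory in this link and the Hellmann–Feynman formula give

$$E[\Gamma]=U\,\partial_zE[\Gamma']\,\partial_{z'}E[\Gamma'']. \tag{11}$$

For a part without edges, $\partial_zE[\emptyset]$ is the occupation of $z$. For one doubled hop on $zz'$,

$$E=\frac{J^2}4\frac{\sigma_z-\sigma_{z'}}{h_z-h_{z'}},\qquad\partial_z\partial_{z'}E=-\frac{J^2}2\frac{\sigma_z-\sigma_{z'}}{(h_z-h_{z'})^3}. \tag{12}$$

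Thus $\Gamma_0$ gives the product in Eq. (9). By (G3), its modulus is $(c_0g^3)^ke^{O(w^{2/3})}$, where $c_0=|U|J^2e^{-3\mu}/2$.

For $1\le s\le s_0$, apply Eq. (11) at all links adjoining clean doubled hops. By Eq. (12) and (G3), the strings contribute at most $c_0^ke^{Csw^{2/3}}$. There remain $O(s)$ components with $O(s)$ edges in total, each carrying at most three field derivatives.

In a component with $b$ edges, all accessible configurations are separated in energy from the initial one by at least $\kappa$, by (G2). The eigenvalue shift is analytic and bounded for couplings up to $c\kappa/b$. Cauchy's estimate bounds the factor from this component by $\kappa^{-2b-4}$.

Relative to $\Gamma_0$, all other graphs therefore contribute at most $\sum_{s\ge1}(ge^{Cw^{0.9}})^s=o(1)$. Together with Eq. (10), this proves the lemma. ∎

The sign in Eq. (9) is what we need. If two candidates have the same $u$ and first differ at level $k$, then for some $y$ their derivatives $\partial_y\Delta$ have opposite signs.

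### 6.2 Amplitude of the collective flip

**Lemma 3.** *Fix a candidate and all fields except $h_x$. For all $g\in I$ outside a fraction $W^{-1/2}$ of $I$, the conditions $h\in G_u$ and $|\Delta|<\delta$ imply*

$$|A|\ge W^{-2m}e^{-w^{1.78}}. \tag{13}$$

*Proof. Step 1: terms of order at most $2m-1+s_0$ are tame.* A completed graph contributing to $A$ is connected, and its sites with an odd number of hops are exactly those of $M$. It has at least $2m-1$ edges, so the order is at least $2m-1-Cw^{3/4}$.

For the orders considered, it has at most $2s_0$ sites outside $M$ and at most $2s_0$ independent cycles. Sites of $M$ are adjacent only when they are consecutive on the path. Hence all but $O(s_0)$ edges lie on distinct bonds of $M$, and the pieces miss only $O(s_0)$ bonds of $M$. Moreover, all but $O(s_0)$ of the sites touched by hops lie in $M$ and are flipped exactly once.

The piece $\Gamma_i$ has at most $|\Gamma_i|+1$ sites, and the pieces cover $M$. So at most $s_0+p$ sites are shared between pieces. Cutting $M$ at shared sites and missed bonds leaves $O(s_0)$ subpaths, each within one piece. All differences are therefore simple.

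Let $A_\le(g,h_x)$ be the sum of these terms.

*Step 2: the leading coefficient.* Use the weak-coupling limit with a separate coupling for each edge. If the active edges form two disconnected sets, both rotations factorize. Thus $A=O(g^{2m-1})$. At this order, parity leaves one graph: a hop on each dimer of $M$, and a link between consecutive dimers.

Let $\omega_i$ be the unperturbed energy of flipping dimer $i$, and put $\nu_i=\omega_1+\dots+\omega_i$. We work at $\nu_m=u\cdot h=0$. Let $\Pi_i$ project on the flipped state of dimer $i$. The $i$th link is $\pm gU\Pi_i\Pi_{i+1}$ plus single-dimer terms, which cannot connect the two sides.

Consider the first $i$ dimers alone. Let $X_i$ be the leading matrix element of $\Pi_i$ between the eigenstates with none and with all of them flipped. Then $|X_1|=|gJ/2\omega_1|$. For $i\le m-2$, first-order perturbation theory in link $i$ gives

$$|X_{i+1}|=\Big|gUX_i\,\frac{gJ}{2\omega_{i+1}}\Big(\frac1{\nu_i}-\frac1{\nu_{i+1}}\Big)\Big|=\Big|\frac{g^2UJ\,X_i}{2\nu_i\nu_{i+1}}\Big|.$$

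Without the last link, $\mathcal U\sigma$ and $\mathcal U\sigma'$ are exact eigenstates that factorize across it. The derivative of $A$ in the coupling of this link is the matrix element of the link plus $(E_{\sigma'}-E_\sigma)\langle\mathcal U\sigma'|\partial\,\mathcal U\sigma\rangle$. The second term is of higher order: its matrix element already needs every other edge, and its prefactor vanishes at zero coupling.

The leading term of $|A|$ is therefore $|gUX_{m-1}\,gJ/2\omega_m|=g^{2m-1}A_0$. Since $\omega_m=-\nu_{m-1}$ and $|\nu_i|\le Cm$,

$$A_0=|J/2|^m|U|^{m-1}\prod_{i<m}\nu_i^{-2}\ge e^{-Cw\ln w}. \tag{14}$$

*Step 3: absence of cancellation.* We may assume that some $h_x$ gives $h\in G_u$ and $|u\cdot h|\le W^{-1/2}$, since otherwise the claim is empty. The disc $|u\cdot h|\le\kappa/2$ in the variable $h_x$ is then near $G_u$.

The terms of $\Delta$ of order at most $s_0$ flip at most $2s_0$ sites and are tame. By Rouché's theorem, their sum has a unique zero $h_x(g)$ in this disc, analytic for $|g|\le W^{-1/2}$. Define

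$$f(g)=g^{1-2m}A_\le(g,h_x(g)).$$

Then $|f(0)|=A_0$. By Eq. (7) and Step 1, the maximum $\bar f$ of $|f|$ on $|g|\le W^{-1/2}$ is at most $e^{Cw^{1.77}}$.

By the Poisson–Jensen formula, $\ln(\bar f/|f|)$ is a non-negative harmonic function plus the Green functions of the zeros of $f$. Its value at $0$ is at most $Cw^{1.77}$. On $I$, Harnack's inequality bounds the harmonic part, and the contribution of zeros of modulus at least $4/W$, by a constant times their values at $0$.

Every other zero contributes at least $w/3$ at $g=0$, so there are $O(w)$ of them. Each contributes at most $2w$ at distances exceeding $W^{-2}$. Excluding these neighborhoods removes less than a fraction $W^{-1/2}$ of $I$. On the rest, $|f|\ge e^{-Cw^{1.77}}$.

Finally, $|\Delta|<\delta$ implies $|h_x-h_x(g)|\le C(\Lambda g)^{s_0}$. Equation (7) then gives

$$|A-g^{2m-1}f(g)|\le g^{2m}\exp\big(Cw^{1.77}-w^{1.8}\big),$$

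and Eq. (13) follows. ∎

## 7. From resonances to the critical disorder

### 7.1 A change of variables

On $G_u$, the function $\Delta-u\cdot h$ is bounded by $W^{-1/2}$ and is $W^{-1/3}$-Lipschitz. For points closer than $\kappa$, the latter follows from Eq. (7). For other points, it follows from boundedness. Extend this function to all real fields with the same two bounds. Do the same for $D(\rho)-D(\sigma)-(\rho-\sigma)\cdot h$.

Let $\Delta_1,\Delta_2$ be such perturbations of linearly independent forms $v_1\cdot h$ and $v_2\cdot h$, with $v_i\in\{0,\pm1\}^B$. Choose two coordinates with a non-zero minor, and shift them by $O(W^{-1/2})$ so that $v_i\cdot\tilde h=\Delta_i(h)$.

The map $h\mapsto\tilde h$ is bi-Lipschitz with Jacobian $1+o(1)$. The image of the cube lies between two concentric cubes with volume ratio $1+o(1)$. Hence, up to factors $1+o(1)$, the probabilities below can be computed with the linear forms. In particular,

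$$\mathbb P(|\Delta_1|<\delta_1,\ |\Delta_2|<\delta_2)\le C\delta_1\delta_2. \tag{15}$$

The density of a sum of $n$ fields is maximal at zero, where it equals $\varphi_n\sim\sqrt{3/(2\pi n)}$. The same change of variables in one coordinate gives

$$\mathbb P(|\Delta|<\delta)=(1+o(1))\,p_0,\qquad p_0=2\delta\varphi_{2m}.$$

### 7.2 Counting resonances

Let $Z$ be the number of candidates with $h\in G_u$ and $|\Delta|<\delta$.

**First moment.** By Eq. (15) and a union bound, the probability that $|\Delta|<\delta$ while (G1) or (G2) fails is $o(p_0)$.

Condition (G3) fails for a given segment with probability at most $2e^{-cw^{1/3}}$, by Bernstein's inequality. Some site of $M$ lies off that segment, and integrating over its field supplies a factor $C\delta$. There are only polynomially many segments in $w$. By Eq. (6),

$$\mathbb EZ=(1+o(1))\,\mathcal Np_0\to\infty.$$

**Pairs with different $u$.** Suppose two candidates agree on $i$ dimers of $M$, with $1\le i<m$. Their linear forms are the sum and the difference of two independent sums, of $2i$ and $2m-2i$ fields. The probability that both are counted is at most

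$$(1+o(1))\,2\delta^2\varphi_{2i}\varphi_{2m-2i}.$$

For $|i-m/2|\le m^{2/3}$, this is $(1+o(1))p_0^2$. The other values of $i$ account for a fraction $O(e^{-cm^{1/3}})$ of all pairs, and each such pair contributes at most $Cmp_0^2$.

**Pairs with the same $u$.** Suppose the candidates first differ at level $k$. By Eq. (6), such pairs form a fraction at most $2W^{-(3+\epsilon)k}$ of all pairs. Choose $y$ as at the end of Sec. 6.1. Fix all fields except $h_x$ and $h_y$, and cover their range by $O(\kappa^{-2})$ squares of side $\kappa$.

On a square meeting $G_u$, use the original, unextended detunings. Both satisfy $\partial_x\Delta=1+o(1)$. Their $y$ derivatives have constant, opposite signs and moduli at least $\theta_k$. By the mean value theorem, the map from $(h_x,h_y)$ to the two detunings is injective on the square. Its Jacobian is at least $\theta_k$ in modulus.

Both candidates are therefore counted with probability at most $C\delta^2/(\kappa^2\theta_k)$. Relative to $(\mathcal Np_0)^2$, these pairs contribute at most

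$$Cm\,\kappa^{-2}e^{Cw^{2/3}}\sum_{k\ge1}\big(e^CW^{-\epsilon}\big)^k=o(1).$$

Identical pairs contribute $\mathbb EZ$. Thus $\mathbb EZ^2\le(1+o(1))(\mathbb EZ)^2$. By Chebyshev's inequality, $Z\ge\mathcal Np_0/2$ with probability $1-o(1)$.

### 7.3 Proof of Theorem 1

Discard a counted candidate if it violates Eq. (13) or the isolation condition

$$|D(\rho)-D(\sigma)|\ge3\eta\quad\text{for all }\rho\ne\sigma,\sigma'\text{ differing from }\sigma\text{ on at most }8m\text{ sites}. \tag{16}$$

By Lemma 3 and integration over $h_x$ and $g$, a candidate is counted and violates Eq. (13) with probability at most $C\delta W^{-1/2}$. For Eq. (16), the vectors $\rho-\sigma$ and $u$ are linearly independent, so Eq. (15) gives at most $C\delta\eta\,e^{Cw\ln w}$. Both bounds are $o(p_0)$. By Markov's inequality, some counted candidate survives with probability $1-o(1)$.

For this candidate, $|D(\sigma')-D(\sigma)|\le\delta+2\|K-D\|<\eta$. By Eq. (16), $K$ has no element from $\sigma$ or $\sigma'$ to any third configuration within $6m$ flips. Elements to more distant configurations have order greater than $3m$.

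The sites outside $B$ are empty. The rest of the Hamiltonian therefore acts only on components of $\mathcal U\sigma$ and $\mathcal U\sigma'$ with a particle on the boundary of $B$. These components have order at least $3m$.

Consequently, the full rescaled Hamiltonian acts on $\mathcal U\sigma$ and $\mathcal U\sigma'$ as

$$K_{\sigma\sigma}+\begin{pmatrix}0&A\\A&\Delta\end{pmatrix},$$

up to an error of norm at most $W^{-5m/2}$. By Eq. (13), both this error and $\Delta$ are $o(|A|)$. Since $\|\mathcal U-1\|\le W^{-1/2}$, Duhamel's formula gives Eq. (3), with

$$t_*=\frac{\pi g}{2|A|}\le e^{Cw^2}$$

in the original units. ∎

### 7.4 Proof of the Corollary

Consider the configurations $\rho$ that differ from $\sigma$ only within distance $2r$ of $x$. There are at most $2^w$ of them. In rescaled units, each satisfies $\|(H-D(\rho))\mathcal U\rho\|\le e^{-w^{1.2}}$, by Eq. (7) and the boundary estimate above.

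If $O$ commutes with $H$ and $\|O\|\le1$, Eq. (16) therefore gives

$$|\langle\mathcal U\rho|O|\mathcal U\sigma\rangle|\le e^{-w^{1.2}}/\eta\qquad(\rho\ne\sigma).$$

Suppose $\mathcal V$ exists, and take $O=\mathcal Vn_z\mathcal V^\dagger$ with $|z-x|\le r$. By locality, $O\sigma$ is within $w^{-2}$ of the span of these configurations. It is thus within $O(w^{-2})$ of a multiple of $\sigma$.

There are $O(w)$ such commuting projections. So $\sigma$ is within $O(1/w)$ of one of their joint eigenspaces, which is invariant in time. By the locality of $\mathcal V^\dagger n_x\mathcal V$, the compression of $n_x$ to this eigenspace is a scalar up to $w^{-2}$. Hence $\langle n_x(t)\rangle$ is constant up to $o(1)$, contradicting Eq. (3). ∎

### 7.5 Proof of Theorem 2

Put $q=\lfloor c_1w\rfloor$ with $c_1$ small, and $g=1/W$. Work on the whole sample for (a), and on the ball of radius $q+1$ around $x$ for (b).

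The number of non-zero vectors $v$ with entries $0,\pm1$ whose support lies in a connected set of at most $q$ sites is at most $Cw^2C^q\le W^{1/8}$. With probability $1-O(W^{-1/8})$, all of them satisfy $|v\cdot h|\ge2W^{-1/4}$.

Use Lemma 1 to remove the corresponding matrix elements. The terms of order $j$ have total norm at most $W^{-2j/3}$. A surviving off-diagonal term has a connected graph with more than $q$ sites, and so has order at least $q$. Thus a unitary $\mathcal U=1+o(1)$ brings the Hamiltonian to $D'+P'$, with $D'$ diagonal and $\|P'\|\le2W^{-2q/3}$.

For (b), the terms of $\mathcal Un_x\mathcal U^\dagger$ of order below $q$ are supported within distance $q$ of $x$. The commutator of $\mathcal Un_x\mathcal U^\dagger$ with the full rescaled Hamiltonian is therefore at most $W^{-q/2}$ in norm. This proves (b).

For (a), the argument of Sec. 7.1 applies to $D'$, with $W^{-1/4}/2q$ in place of $\kappa$. A union bound over $4^{Ld}$ pairs shows that all level spacings of $D'$ exceed $5^{-Ld}/w$, with probability $1-o(1)$. For $Ld\le cw^2$ with $c$ small, this is much larger than $\|P'\|$.

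A second application of Lemma 1 then diagonalizes the Hamiltonian by a unitary $1+o(1)$. Every $n_x$ is thus within $o(1)$ of a conserved operator. ∎

## 8. Summary

We have studied localization of all states in the nearest-neighbor model (2). The conclusions are as follows:

1. For $L\times L$ samples, the critical disorder satisfies $\ln W_c=\Theta(L)$. It lies far above the avalanche scale in Eq. (1).
2. For long strips, $W_c\ge2^{(7/6-o(1))d}$, which is exponentially larger than the avalanche threshold.
3. In arbitrarily large 2D samples at fixed strong disorder, most sites are not frozen. The shortest time in which a typical site can be flipped is $\exp[\Theta(\ln^2W)]$.
4. The instability occurs for typical disorder. It excludes LIOMs whose range stays bounded as $W\to\infty$.

These results have definite limits. The resonant configurations are rare and depend on the sample. We prove neither thermalization nor decay of the columnar imbalance, so Eq. (1) may still describe typical initial states. The estimates are also asymptotic, and require much stronger disorder than the MPS simulations of Refs. [4,5]. They show that the absence of avalanches does not suffice for all states to be localized.

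Three problems remain open:

1. The optimal exponent for strips is unknown. We used only one bit for every two spectator sites, so $7/6$ can probably be increased.
2. It would be useful to know whether tuned resonances can combine into a bath that affects typical states.
3. Since no rare regions are involved, a similar instability may exist in 2D quasi-periodic potentials. Our counting uses independent fields and does not cover that case.
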